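\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathbb P\mathcal{ML}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Zbar}{\overline Z}
\newcommand{\head}[1]{\medskip\noindent{\bf\boldmath #1 }\nopagebreak[4]}
\newcommand{\qed}{\nopagebreak[4]\hfill\rule{2mm}{2.5mm}\bigskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{\bf The simple length spectrum is Poisson}
\author{Claude}
\date{Autonomous unpublished manuscript}

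\begin{document}
\maketitle

\begin{abstract}
We show that on almost every compact hyperbolic surface of genus $g\ge2$,
the lengths of the simple closed geodesics, viewed at the scale of their mean
spacing, converge to a Poisson process. Geodesics with neighboring lengths
behave like independent random laminations. The proof uses Thurston's stretch
maps and mixing on the space of affine lattices. It applies to any set of
multicurves that equidistributes at a polynomial rate.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

Let $\cT_g$ be the Teichm\"uller space of compact hyperbolic surfaces of genus
$g\ge 2$, and let $\ML_g$ be the space of measured laminations. Both have dimension
\[
  n=6g-6 .
\]
Let $\Vol$ be Thurston's measure on $\ML_g$, scaled to give the set of
multicurves $\ML_g(\Z)$ density one, and let $B_X=\{\lambda:\ell_X(\lambda)\le1\}$.

Mirzakhani \cite{Mir} showed that the number of simple closed geodesics of
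length at most $L$ on $X$ is asymptotic to $\Delta\Vol(B_X)L^n$, where
$\Delta>0$ depends only on $g$. Thus if we list the {\em normalized lengths}
\begin{equation}
\label{eq:tau}
  \tau(\gamma)=\Delta\Vol(B_X)\,\ell_X(\gamma)^n
\end{equation}
in increasing order, $\tau_1\le\tau_2\le\cdots$, their mean spacing is one.
This paper determines the local statistics of that sequence.

\begin{theorem}
\label{thm:gaps}
For almost every $X\in\cT_g$, and for all $s>0$ and $k\ge0$, we have
\[
  \lim_{T\to\infty}\frac1T\,
  \big|\{t\in[0,T]:\ \tau_j\in[t,t+s]\text{ for exactly $k$ values of $j$}\}\big|
  =e^{-s}\,\frac{s^k}{k!}
\]
and
\[
  \lim_{J\to\infty}\frac1J\,\#\{j\le J:\ \tau_{j+1}-\tau_j>s\}=e^{-s}.
\]
\end{theorem}

In terms of hyperbolic length, the theorem concerns windows of width about
$L^{-(6g-7)}$ near $L$. Some surfaces must be excluded, since an isometry of $X$
that acts nontrivially on $\ML_g$ forces most lengths to be repeated.

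\head{Random simple curves.}
McMullen and Torkaman \cite{MT} embed $\cT_g$ in the space of geodesic currents
by means of the average simple curve
\[
  S_X=\int_{B_X}\lambda\;d\!\Vol(\lambda).
\]
The underlying probability law is the measure $\mu_X$ on $\PML_g$ obtained by
projecting normalized volume on $B_X$. Their current records the simple
geodesics of $X$ in bulk. Our main result says that the individual geodesics,
taken in order of length, behave like independent samples from $\mu_X$.

Call a set $\cA\subset\ML_g(\Z)$ {\em regular, of density $\Delta>0$}, if there
is a $c>0$ such that
\begin{equation}
\label{eq:regular}
  N^{-n}\sum_{x\in\cA}f(x/N)=\Delta\int f\,d\!\Vol+O(\|f\|N^{-c})
\end{equation}
for all Lipschitz functions $f$ supported in any given bounded part of a train
track chart. Here $\|f\|$ is the sum of $\sup|f|$ and the Lipschitz constant.
Eskin, Mirzakhani and Mohammadi count the points of a mapping class group orbit
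in small sectors of a train track chart, with a power saving
\cite[Theorem 7.1]{EMM}. Summing over sectors shows that the simple closed
curves of each topological type form a regular set. So does the set of all
simple closed curves. Given a regular set, we define $\tau(\gamma)$ by
(\ref{eq:tau}), using its density.

\begin{theorem}
\label{thm:main}
Let $\cA$ be a regular set, and choose $t$ uniformly in $[0,T]$. For almost
every $X\in\cT_g$, the point process
\[
  \{(\tau(\gamma)-t,\ [\gamma]):\gamma\in\cA\}\subset\R\times\PML_g
\]
converges in law, as $T\to\infty$, to the Poisson process of intensity
$ds\times\mu_X$.
\end{theorem}

One consequence is that $S_X$ can be read off from a typical window of the
spectrum, as soon as the window is long compared to the mean spacing.

\begin{cor}
\label{cor:SX}
Let $X$ be as in Theorem \ref{thm:main}. If $H\to\infty$ and $H/T\to0$, then
\[
  \frac1H\sum_{\gamma\in\cA,\ \tau(\gamma)\in[t,t+H]}\frac{\gamma}{\ell_X(\gamma)}
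  \ \longrightarrow\ \frac{S_X}{\ell_X(S_X)}
  \quad\text{in probability.}
\]
\end{cor}

\head{Walls in Teichm\"uller space.}
The theorem also describes the spectrum near $X$. Define $L$ by
$t=\Delta\Vol(B_X)L^n$, and consider the walls
$\{X':\ell_{X'}(\gamma)=L\}$, $\gamma\in\cA$.

\begin{cor}
\label{cor:walls}
Let $X$ be as in Theorem \ref{thm:main}. When magnified about $X$ by the factor
$L^n$, the walls converge in law to a Poisson process of hyperplanes in
$T_X\cT_g$. The mean number of hyperplanes separating $0$ from $v$ is
\[
  (n+1)\,\Delta\int_{B_X}|d\ell_\lambda(v)|\;d\!\Vol(\lambda).
\]
\end{cor}

This expression defines a Finsler metric, invariant under the mapping class
group. It is one candidate for the metric sought in \cite[\S1, Question 2]{MT}.

\head{Outline of the proof.}
Consider curves of length about $N$. We cut $\ML_g$ into thin cones, called
{\em cells}, of angular width $\delta=N^{-\epsilon}$. A cell rarely contributes
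to a given window, so the task is to show that different cells contribute
independently. Varying $X$ and the window supplies only $n+1$ parameters, while
we need independence for any number of cells. There are three steps.
\begin{enumerate}
\item
On each cell $a$, length is linear up to an error smaller than every power of
$1/N$ (\S\ref{sec:cells}). Consequently there is a direction $s_a$ in $\cT_g$
that stretches all the curves in $a$ at the same rate. For most pairs of cells
these directions are different (\S\ref{sec:stretch}).
\item
The multicurves in $a$ with length near a given value are described by an
affine lattice. Motion along $s_b$ fixes the contribution of the cell $b$, and
moves the lattice of $a$ by a unipotent flow. Mixing of this flow makes the
lattice of $a$ independent of the other cells (\S\ref{sec:grids}).
\item
It remains to select the lattice points that lie in $\cA$; for
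Theorem \ref{thm:gaps}, those that represent connected curves. We use no
arithmetic information about this selection. What matters is that it is
constant along each wall, and that a function with no low frequencies has small
average over most hyperplanes (\S\ref{sec:select}).
\end{enumerate}
Second moment estimates are collected in \S\ref{sec:pairs}, and the proof is
completed in \S\ref{sec:poisson}.

\head{Notation and conventions.}
Fix a regular set $\cA$ and a relatively compact coordinate ball
$\cB\subset\cT_g$. Norms, angles and volumes on $\cB$ are Euclidean, and all
estimates are uniform for $X$ in a neighborhood of its closure. We write
$d\ell_\lambda$ for the differential of $X\mapsto\ell_X(\lambda)$.

The exponents $c,C>0$ may change from line to line. They depend only on $g$, on
$\cA$, and on the number $k$ of cells under discussion. In particular they do not
depend on $\epsilon$. The constants implicit in $\ll$, $\asymp$ and $O(\cdot)$
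may depend on all the data that are fixed before $N\to\infty$. A quantity is
{\em tiny} if it is $O(\exp(-\delta^{-c}))$.

\head{Questions.}
\begin{enumerate}
\item
The proof gives no explicit surface for which Theorem \ref{thm:gaps} holds.
Can one exhibit such a surface?
\item
We prove convergence in law. Do all the correlation functions converge as well?
\item
What is the limiting process for curves of a fixed non--simple type?
\end{enumerate}

\head{Notes and references.}
The power saving in \cite{EMM} counts simple geodesics in windows of width
$L^{1-c}$ on every surface. McShane and Parlier \cite{MP} show that the simple
lengths are distinct on a generic surface. The Poisson law of Mirzakhani and
Petri \cite{MiP} concerns a different regime: bounded lengths, with $g\to\infty$.

Theorem \ref{thm:gaps} is analogous to the Berry--Tabor conjecture \cite{BT} on
the values of a homogeneous function at lattice points. Poisson laws for
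infinite--dimensional families of random functions are due to Sinai \cite{Sin}
and Major \cite{Maj}. For correlations of bounded order on flat tori, see
\cite{Sar}, \cite{Van} and \cite{EMMo}. The use of affine lattices to study the
values of a linear form follows Marklof \cite{Mar}.

The extreme flatness of length functions goes back to Thurston \cite{Th} and
McShane--Rivin \cite{MR}. Our \S\ref{sec:cells} is a quantitative form of ideas
in \cite{Bon} and \cite{SB}. The argument in \S\ref{sec:select} was suggested by
the theory of stationary line processes \cite{Dav}, \cite{Kal}.

\section{Cells}
\label{sec:cells}

In this section we cover most of $\ML_g$ by cones on which length is very
nearly linear.

\head{Coordinates.}
The standard train tracks attached to a system of Dehn coordinates give
finitely many disjoint open polyhedral cones whose closures cover $\ML_g$
\cite[\S\S2.6--2.7]{PH}. We take the tracks to be complete and trivalent. On
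each cone choose linear coordinates $x\in\R^n$ in which the multicurves are the
points of $\Z^n$ and $x_1\asymp|x|$. Write
\[
  x=x_1\cdot(1,y),\qquad y\in\R^{n-1}.
\]
Each cone carries Thurston's symplectic form $\omega$ \cite[\S3.2]{PH}. When two
multicurves carried by the track cross, they do so while running along a common
train path. Orienting both strands the same way gives the crossing a sign, and
we normalize $\omega$ to be the sum of these signs. Thus
$|\omega(x,x')|\le i(x,x')$.

\head{Good cubes.}
Let $\eta=1/n^2$ and let $\delta>0$ be small. Tile $\R^{n-1}$ by cubes $Q$ of
side $\delta$, and let $Q^-\subset Q\subset Q^+$ be the concentric open cubes of
sides $\delta-\delta^2$ and $\delta^\eta$. Say $Q$ is {\em good} if the cone over
$Q^+$ lies in the train track cone and meets no hyperplane
\[
  \{x:h\cdot x=0\},\qquad h\in\Z^n,\quad 0<|h|\le\delta^{-\eta/2n}.
\]
A {\em cell} $a$ is the cone over $Q_a^-$, where $Q_a$ is a good cube.

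There are $O(\delta^{1-n})$ cells. Since only $O(\delta^{-\eta/2})$ hyperplanes
are excluded, for $N\ge\delta^{-2}$ we have
\begin{equation}
\label{eq:outside}
  \#\{x\in\ML_g(\Z):|x|\le N,\ x\text{ lies in no cell}\}\ll\delta^{\eta/2}N^n .
\end{equation}

\begin{theorem}
\label{thm:flat}
For each cell $a$ there is a smooth map $\xi_a:\cT_g\to\R^n$ with the following
properties on $\cB$.
\begin{enumerate}
\item[(i)]
For $x=(1,y)$ with $y\in Q_a^+$, the function $\ell_X(x)-\xi_a(X)\cdot x$ and its
derivative in $X$ are tiny.
\item[(ii)]
The derivatives of $\xi_a$ of each order $\ge0$ are $O(\delta^{-\eta})$, and
$|\det d\xi_a|\asymp1$.
\item[(iii)]
If $x$ and $x'$ lie in different cells, then
$|d\log\ell_x-d\log\ell_{x'}|\gg\delta^C$.
\end{enumerate}
\end{theorem}

\head{Proof of (i).}
Lifts of train paths to the universal cover of $X$ are uniform quasigeodesics
\cite[\S\S1.4--1.5]{PH}. Given a bi--infinite train path with a marked branch,
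project the two ends of that branch to the associated geodesic, and let $f_X$ be
the signed distance between the projections. The length of a multicurve is the
sum of $f_X$ over all its passages through branches, since this sum telescopes.
If two paths agree for $m$ steps on both sides of the marked branch, their
values of $f_X$ differ by $O(\rho^m)$, where $\rho<1$ depends on $\cB$. Hence
\begin{equation}
\label{eq:paths}
  \ell_X(x)=\sum_\pi f_X(\pi)\,x(\pi)+O(\rho^m|x|).
\end{equation}
Here $\pi$ runs over the train paths of length $2m+1$, $f_X(\pi)$ is the value on
some extension of $\pi$, and $x(\pi)$ is the number of times $x$ traverses $\pi$.
By homogeneity and continuity, (\ref{eq:paths}) also holds for real $x$.

Thicken each branch to a band whose width is its weight, and develop these bands
along $\pi$. Then $x(\pi)$ is the length of the intersection of $2m+1$
intervals. Their endpoints are integral linear forms in $x$, with coefficients
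$O(m)$. Take $m$ to be a small multiple of $\delta^{-\eta/2n}$. Since $Q_a$ is
good, the order of the endpoints is constant on the cone over $Q_a^+$. So
$x(\pi)$ is {\em linear} there, for all paths of length at most $2m+1$. Thus
$\ell_X$ differs from a linear form by a tiny multiple of $|x|$.

Choose rational vectors $v_j=(1,y_j)$, $1\le j\le n$, where the $y_j$ span a
simplex in $Q_a^+$ of bounded shape and size $\asymp\delta^\eta$. Define $\xi_a$ by
\[
  \xi_a(X)\cdot v_j=\ell_X(v_j).
\]
The inverse of the matrix $(v_j)$ is $O(\delta^{-\eta})$, so the function in (i)
is tiny. The derivatives of $\ell_X(\lambda)$ in $X$ are continuous in $\lambda$
\cite{Ker}, which gives the upper bounds in (ii). Finally, a tiny function whose
second derivatives are $O(\delta^{-\eta})$ has tiny first derivatives.

\head{Proof of (ii).}
It remains to estimate the determinant. By Wolpert's formula \cite{Wol}, the
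Weil--Petersson Poisson bracket, suitably normalized, satisfies
\[
  \{\ell_{v_i},\ell_{v_j}\}=\sum\cos\theta ,
\]
a weighted sum over the crossings of $v_i$ and $v_j$.

A nonnegative linear form on an open cone is either positive or identically
zero. So $v_i$ and $v_j$ traverse the same paths of length at most $2m+1$. If
they crossed along a common path with fewer than $2m$ branches, then by
extending the two strands one step at each end we would find that $v_i$ crosses
itself. Therefore all crossings occur along long common paths. At each of them,
$\cos\theta$ differs from the sign of the crossing by a tiny amount.

It follows that $\{\xi_a\cdot v_i,\xi_a\cdot v_j\}-\omega(v_i,v_j)$ is tiny.
In other words, up to a tiny error, $d\xi_a$ sends the Poisson tensor to the
matrix of $\omega$. Both are nondegenerate, so $|\det d\xi_a|\asymp1$.

\head{Proof of (iii).}
By \cite[Theorem 5.1]{Th}, the map $\lambda\mapsto d\log\ell_\lambda$ embeds
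$\PML_g$ as the boundary of a convex neighborhood of $0$ in $T_X^*\cT_g$. In
particular $\lambda\mapsto d\ell_\lambda$ is injective.

Let $x\in a$, with $x_1=1$. There is a ball $D$ about $x$, of radius
$\asymp\delta^2$, that meets no other cell. On $D$, the map
$\lambda\mapsto d\ell_\lambda$ is a tiny perturbation of a linear map whose
inverse is $O(\delta^{-C})$. By Brouwer's theorem, the image of $D$ contains a
ball of radius $\gg\delta^C$ about $d\ell_x$. By injectivity, no positive
multiple of $d\ell_{x'}$ lies in that ball. This gives (iii).
\qed

\begin{cor}
\label{cor:slab}
For any nonzero $h\in\R^n$ and any $t>0$, the set of $X\in\cB$ with
$|\xi_a(X)\cdot h|\le t$ has measure $O(\delta^{-2}t/|h|)$.
\end{cor}

\head{Proof.}
By (ii), $\xi_a$ is injective on balls of radius $\delta^{(n+1)\eta}$, with
Jacobian $\asymp1$ and image of bounded diameter. We can cover $\cB$ by
$O(\delta^{-2})$ such balls.
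\qed

\section{Stretch vectors}
\label{sec:stretch}

Define the {\em stretch vector} $s_a(X)\in T_X\cT_g$ of a cell by
\[
  d\xi_a(s_a)=\xi_a .
\]
By Theorem \ref{thm:flat}, $s_a$ and its first derivatives are $O(\delta^{-C})$.
Let $\angle_X(a,b)$ be the angle between the lines $\R s_a(X)$ and $\R s_b(X)$.
In this section we prove that this angle is seldom small.

\begin{theorem}
\label{thm:angle}
For every $X\in\cB$ and every cell $a$, we have $|s_a|\asymp1$ and
\[
  \#\{b:\angle_X(a,b)\le2\delta\}\ll\delta^{1-n}\,|\log\delta|^{-3}.
\]
\end{theorem}

The proof rests on a quantitative form of Thurston's principle that maximally
stretched geodesics do not cross.

\begin{lemma}
\label{lem:stretch}
Let $\lambda$ be a measured lamination with maximal support and length
$\asymp1$. There is a vector $s\in T_X\cT_g$ such that
\[
  f(\mu)=\ell_X(\mu)-d\ell_\mu(s)
\]
is nonnegative on $\ML_g$ and vanishes at $\lambda$. Moreover, every weighted
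multicurve $\mu$ of length $O(1)$ satisfies
\[
  i(\lambda,\mu)\ll|\log\delta|^{-1}+\delta^{-1/2}f(\mu).
\]
\end{lemma}

\head{Proof.}
Let $s$ be the initial velocity of the stretch path along $\lambda$
\cite[\S\S2--4]{Th}. The stretch map at time $t$ multiplies length on $\lambda$ by
$e^t$. Each complementary ideal triangle is the union of a central region, where
the map is an isometry, and three spikes. In a spike the map contracts the
horocycles, and expands the {\em radial} geodesics orthogonal to them by $e^t$.

Thus $f(\lambda)=0$. Let $\vartheta$ be the angle between $\mu$ and the radial
direction, with $\vartheta=\pi/2$ in the central regions. The stretch map
multiplies the speed of $\mu$ by at most
$(e^{2t}\cos^2\vartheta+\sin^2\vartheta)^{1/2}$. Differentiating at $t=0$ gives
\[
  f(\mu)\ge\int_\mu\sin^2\vartheta\ \ge 0 .
\]
The radial geodesic through a point of a spike continues for distance at least
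$\log2$ in both directions without crossing $\lambda$. So at distance $r$ from a
leaf, it is parallel to that leaf up to an angle $O(r)$. Consequently, if $\mu$
crosses a leaf at angle $\theta$, then $|\sin\vartheta|\ge\frac12\sin\theta$
almost everywhere on an arc of $\mu$ of definite length about the crossing. A
unit arc has $\lambda$--measure $O(1)$, and hence
\[
  \iint\sin^2\theta\;d\lambda\,d\mu\ll f(\mu).
\]
So the crossings with $\sin\theta\ge\delta^{1/4}$ have mass
$O(\delta^{-1/2}f(\mu))$.

To treat the other crossings, consider pairs of points at distance at most one
in the universal cover, one on a lift of $\lambda$ and one on a lift of $\mu$.
Modulo $\pi_1(X)$, the set of such pairs has mass $O(1)$ for the product of the
two length measures. Each pair of leaves crossing with $\sin\theta<\delta^{1/4}$
contributes $\gg|\log\delta|$ to this mass. These crossings therefore have mass
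$O(|\log\delta|^{-1})$.
\qed

\head{Proof of Theorem \ref{thm:angle}.}
Laminations with maximal support are dense. Choose one, $\lambda_b$, in each cell
$b$, with first coordinate one. Let $s_b'$ and $f_b$ be given by the Lemma. Then
$s_b'$ has length one in Thurston's asymmetric norm $\sup_\mu d\log\ell_\mu(s)$,
and so $|s_b'|\asymp1$.

On a ball of radius $\asymp\delta$ about $\lambda_b$, the function $f_b$ differs by a
tiny amount from the linear form $(\xi_b-d\xi_b(s_b'))\cdot x$. Since $f_b$ is
nonnegative and vanishes at the center, this form is tiny. Thus $s_b-s_b'$ is
tiny, and $f_b(x)/|x|$ is tiny for $x\in b$.

Sort the cells with $\angle_X(a,b)\le2\delta$ into boundedly many classes,
according to their train track and the sign of $s_a\cdot s_b$. If $b$ and $b'$
are in the same class, then $|s'_b-s'_{b'}|\ll\delta$. Hence $f_b(\mu)\ll\delta$
for every rational $\mu\in b'$ with first coordinate one, and the Lemma gives
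$i(\lambda_b,\mu)\ll|\log\delta|^{-1}$.

Let $U$ be the set of points with $x_1\le1$ in the cells of one class. Since
cells have width $\delta$, we conclude that
\[
  |\omega(x,x')|\ll|\log\delta|^{-1}\quad\text{for all }x,x'\in U .
\]
The determinant of $n$ vectors is a constant multiple of the Pfaffian of their
symplectic products. For vectors in $U$ it is therefore $O(|\log\delta|^{-n/2})$.
Choose $n$ vectors in $\overline U$ that maximize it. By Cramer's rule, every point
of $U$ is a combination of these with coefficients in $[-1,1]$. So
$\Vol(U)\ll|\log\delta|^{-n/2}$. Each cell contributes volume
$\asymp\delta^{n-1}$ to $U$, and $n/2\ge3$.
\qed

\section{Pairs of curves}
\label{sec:pairs}

In this section we introduce the counting function of a cell and estimate its
second moments. From now on $N$ is large and $\delta=N^{-\epsilon}$, where
$\epsilon>0$ is small. A tiny quantity is then smaller than every power of $1/N$.

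\head{Windows.}
Let $\Omega=\cB\times(0,1)$. A point $z=(X,u)\in\Omega$ specifies a surface and a
length $Ne^u$. For $x$ in the cone over $Q_a^+$, let
\[
  p_x(z)=N^nP_x(z),\qquad P_x(z)=\log\big(\xi_a(X)\cdot x/N\big)-u .
\]
This is the position of $x$ in the spectrum relative to $Ne^u$, in units
comparable to the mean spacing. The differential $dP_x$ depends only on $y$ and
$z$, and it is bounded. It annihilates the vector
\[
  \mathbf s_a=(s_a,1).
\]
For fixed $z$, and $p=p_x(z)$ with $|p|\ll N$, Lebesgue measure is given by
\begin{equation}
\label{eq:J}
  dx=(1+O(1/N))\,J_a\;dp\,dy,\qquad
  J_a(z,y)=\frac{e^{nu}}{(\xi_a(X)\cdot(1,y))^{n}}\asymp1 .
\end{equation}
A cell contains $O(\delta^{n-1}N^n)$ multicurves of norm $O(N)$. So for every $X$
and $1\le W\ll N$, we have
\begin{equation}
\label{eq:trivial}
  \int_0^1\#\{x\in\Z^n\cap a:|p_x(X,u)|\le W\}\,du\ll W\delta^{n-1}.
\end{equation}

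\head{Counting functions.}
Fix a continuous function $\phi:\R\times\PML_g\to[0,1]$ that is uniformly
Lipschitz in its first variable $p$, and vanishes for $|p|\ge W_0$. Choose a point
$x_a$ in each cell and put $\phi_a(p)=\phi(p,[x_a])$. For $1\le W\le N$, let
$\phi_a^W(p)=W^{-1}\phi_a(p/W)$ and define
\[
  Z_a^W(z)=\sum_{x\in\cA\cap a}\phi_a^W(p_x(z)),\qquad
  \Zbar_a(z)=\Delta\int_\R\phi_a\,dp\int_{Q_a^-}J_a\,dy .
\]
Write $Z_a=Z_a^1$. Its expected value $\Zbar_a$ satisfies
$\Zbar_a\ll\delta^{n-1}$ and $\|\Zbar_a\|\ll1$.

By a {\em weight of size $M$} we mean a function $\chi$, supported in a fixed
compact subset of $\Omega$, with $\|\chi\|\le M$. We always assume $M\ge1/\delta$.

\begin{prop}
\label{prop:pairs}
For any weight $\chi\ge0$ of size $M$, and any cells $a\ne b$, we have
\begin{align}
\label{eq:ab}
  \int\chi\,Z_aZ_b\,dz&=\int\chi\,\Zbar_a\Zbar_b\,dz+O(M^CN^{-c}),\quad\text{and}\\
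\label{eq:aa}
  \int\chi\,(Z_a^W-\Zbar_a)^2\,dz&\ll M^C(W^{-1}+N^{-c}).
\end{align}
\end{prop}

\head{Proof.}
Allow $a=b$ for the moment. For real points $x\in a$ and $x'\in b$, let
\[
  I(x,x')=N^{2n}\int\chi\;\phi^W_a(p_x)\,\phi^W_b(p_{x'})\,dz .
\]
This vanishes unless $|x|\asymp|x'|\asymp N$. Suppose $|dP_x-dP_{x'}|\ge r$ on
$\Omega$, with $r\le1$. Both differentials take the value $-1$ on
$\partial/\partial u$, so $P_x$ and $P_{x'}$ can be used as two of the coordinates
on any ball of radius $(r/M)^C$. Make this change of variables, using a partition
of unity. Since $N^n\phi_a^W(N^nP)$ has bounded integral in $P$, we find that $I$
and its derivative with respect to $(x/N,x'/N)$ are $O((M/r)^C)$.

For $a\ne b$ we can take $r=\delta^C$, by Theorem \ref{thm:flat}. Apply
(\ref{eq:regular}) in each variable, after smoothing the edges of the cells at
scale $N^{-c}$. This replaces the sum of $I$ over $\cA\times\cA$ by $\Delta^2$ times
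its integral. Integrating first in $x$ and $x'$, using (\ref{eq:J}), we obtain
(\ref{eq:ab}).

Now let $a=b$, and expand $(Z_a^W)^2$. The terms with $x=x'$ contribute $O(M/W)$, by
(\ref{eq:trivial}). For $x\ne x'$, the integrand of $I$ vanishes unless
$|\xi_a\cdot(x-x')|\ll WN^{1-n}$ and $u$ lies in an interval of length $O(WN^{-n})$.
So Corollary \ref{cor:slab} gives
\[
  I(x,x')\ll M^CN/|x-x'| .
\]
Let $r_0$ be a small negative power of $N$. By this bound, the pairs with
$|y-y'|\le2r_0$ contribute $O(M^Cr_0)$, both to the sum and to the corresponding
integral. Remove them with a Lipschitz cutoff. For the remaining pairs we can take
$r=\delta^Cr_0$, by Theorem \ref{thm:flat}(ii), and argue as before. Thus
\[
  \int\chi\,(Z_a^W)^2=\int\chi\,\Zbar_a^2+O\big(M^C(W^{-1}+N^{-c})\big).
\]
The same argument with one curve, using $P_x$ as a coordinate in place of $u$,
gives $\int\chi\Zbar_aZ_a^W=\int\chi\Zbar_a^2+O(M^CN^{-c})$. Together these yield
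(\ref{eq:aa}).
\qed

\head{Crowding.}
Say $a$ is {\em crowded} at $X$ if, for some $u\in(0,1)$, two distinct multicurves
$x,x'\in a$ satisfy $|p_x|,|p_{x'}|\le W_0$. If $a$ is not crowded at $X$, then
$Z_a(X,u)\le1$ for all $u$.

\begin{prop}
\label{prop:crowd}
The set of $X\in\cB$ at which a given cell is crowded has measure $O(\delta)$.
\end{prop}

\head{Proof.}
The vector $h=x-x'$ satisfies $0<|h|\ll\delta^{1-\eta}N$ and
$|\xi_a(X)\cdot h|\ll N^{1-n}$. Summing Corollary \ref{cor:slab} over all such $h$
bounds the measure by $O(\delta^{(1-\eta)(n-1)-2})$, and $n\ge6$.
\qed

\section{Affine lattices}
\label{sec:grids}

In this section we show that the set of {\em all} multicurves in one cell is
independent of the contributions of other cells.

\head{Invariant functions.}
Say $G:\Omega\to[-1,1]$ is {\em $b$--invariant} if there is a function $\cE$, with
$\int\cE\,dz\ll1/N$, such that
\[
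  \big|G\big(z+N^{-n}(t\,\mathbf s_b(z)+e)\big)-G(z)\big|\le\cE(z)
\]
whenever $|t|\le N$ and $|e|\le N^{-2}$. A product of two $b$--invariant functions is
$b$--invariant. The examples we need are
\[
  Y_b=\min(1,Z_b)
\]
and its translates $Y_b(z+N^{-n}v)$ with $|v|\le N$. Indeed, since
$dP_x(\mathbf s_b)=0$, the displacement above changes $p_x$ by $O(N^{-2})$ for
every $x\in b$, and we can apply (\ref{eq:trivial}).

Say $G$ is {\em $M$--transverse to $a$} if it is a product $G_1G_2\cdots G_k$ of
measurable functions with values in $[-1,1]$, where:
\begin{enumerate}
\item for each $j\ge2$, $G_j$ is $b_j$--invariant for some cell $b_j$; and
\item $G_1$ depends only on $X$, and vanishes unless $\angle_X(a,b_j)\ge1/M$ for all $j\ge2$.
\end{enumerate}
No condition is placed on the angles between the cells $b_j$. The factor $G_1$ will
allow us to draw conclusions about individual surfaces.

\begin{theorem}
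\label{thm:grid}
Let $\psi(z,p,y)$ satisfy $\|\psi\|\le M$. Assume it vanishes unless $|p|\le M$,
$y\in Q_a$, and $z$ lies in a fixed compact subset of $\Omega$. Let
\[
  \nu(z)=\sum_{x\in\Z^n,\ x_1>0}\psi(z,p_x(z),y),\qquad
  \overline\nu(z)=\iint\psi\,J_a\;dp\,dy .
\]
Then for every $G$ that is $M$--transverse to $a$, we have
\[
  \Big|\int(\nu-\overline\nu)\,G\,dz\Big|\ll M^CN^{-c}.
\]
\end{theorem}

\head{The space of grids.}
A {\em grid} is a translate of a unimodular lattice in $\R^n$. The space $\cG$ of
grids is a homogeneous space for $\SL_n(\R)\ltimes\R^n$, with an invariant
probability measure. It is a torus bundle over the space of lattices. For a
function $f$ on $\cG$, the Lipschitz constant in $\|f\|$ is taken with respect to
the action of group elements near the identity. Composition with a group element
whose entries are at most $H\ge2$ multiplies $\|f\|$ by $O(H^C)$.

Write points of $\R^n$ as $(r,w)\in\R\times\R^{n-1}$. An affine function $A(w)$
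determines a flow on $\cG$, by
\[
  U^t(r,w)=(r+tA(w),\,w).
\]
All these flows commute. We will use three facts.

\head{(A) Shears are mixing.}
{\em If the coefficients of $A$ are at most $M$, and its linear part has norm at
least $1/M$, then}
\[
  \Big|\int f\cdot(f\circ U^t)-\Big(\int f\Big)^2\Big|\ll M^C\|f\|^2(1+|t|)^{-c}.
\]
After conjugation by a translation, $U^t$ lies in $\SL_n(\R)$. This group acts
ergodically on $\cG$, since $\SL_n(\Z)$ acts ergodically on $\R^n/\Z^n$. For $n\ge3$,
its unitary representations without invariant vectors have uniform polynomial decay
of matrix coefficients \cite{Cow}. For the passage to Lipschitz vectors, see
\cite[Appendix]{KM1}.

\head{(B) Translations are mixing on average.}
{\em If $A$ is constant, $|A|\ge1/M$, and $f$ has mean zero on every torus fiber,
then for $t,t'$ independent and uniform in $[0,H]$ we have}
\[
  \E\Big(\int(f\circ U^t)(f\circ U^{t'})\Big)^2\ll M^C\|f\|^4H^{-c}.
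\]
To see this, expand $f$ on each fiber in a Fourier series, indexed by the nonzero
vectors of the dual lattice. Let $\sigma$ be the spectral measure of $f$ for unit speed
translation in $r$. The frequencies of norm greater than $D$ carry mass
$O(\|f\|^2D^{-2})$. Applying Siegel's mean value theorem \cite{Sie} to the others, we
find $\sigma(I)\ll\|f\|^2(D^{n-1}|I|+D^{-2})$ for any interval $I$. Thus
$\sigma(I)\ll\|f\|^2|I|^c$. The expectation above is at most a constant times
$\sigma(\R)\sup\{\sigma(I):|I|=M/H\}$, and (B) follows.

\head{(C) Horospheres equidistribute.}
For $\alpha\in\R^{n-1}$ and $\beta\in\R$, consider the grid
\[
  \cL(\alpha,\beta)=\big\{\big(N^{n-1}(q+\alpha\cdot h-N\beta),\ h/N\big):
  (q,h)\in\Z\times\Z^{n-1}\big\}.
\]
{\em If $\varrho$ is a probability density supported in a fixed bounded set, then}
\[
  \int f(\cL(\alpha,\beta))\,\varrho(\alpha,\beta)\,d\alpha\,d\beta
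  =\int f+O(\|f\|\,\|\varrho\|\,N^{-c}).
\]
When $f$ depends only on the underlying lattice, this is the effective
equidistribution of expanding horospheres \cite[Proposition 2.4.8]{KM1}, \cite{KM2};
Lipschitz data are handled by smoothing. In general, replace $\Z^n$ by $\Z^n+e$, with
$e\in[0,1]^n$. This amounts to changing $\beta$ by $O(1/N)$ and then translating the
grid by $O(1/N)$. So it changes the left side by $O(\|f\|\|\varrho\|/N)$. Averaging over
$e$ replaces $f$ with its mean on each fiber, and we are back in the first case.

\head{Proof of Theorem \ref{thm:grid}.}
We use parameters
\[
  R<H_1<\cdots<H_k<K<N,
\]
each a sufficiently large fixed power of its predecessor; so $R=N^c$. We will bound
the integral by $O(M^CR^{-c})$. It is trivially $O(M^2)$, so we may assume $M\le R$.
We may also assume $\psi\ge0$.

\smallskip\noindent{\em 1. Localization.}
Let $\E_z$ denote the average against a smooth bump of radius $1/K$, centered at
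$z_0=(X_0,u_0)$. It suffices to bound $\E_z[(\nu-\overline\nu)G]$, and then integrate over
$z_0$. We may assume that $G_1$ is nonzero somewhere on the bump, so
$\angle_{X_0}(a,b_j)\ge1/2M$ for all $j$.

Using $p_x$ as a coordinate in place of $u$, we see that $N^n\E_z\psi(z,p_x,y)$ is a
function of $x/N$ with Lipschitz norm $O(K^C)$. Comparing its sum with its integral gives
\begin{equation}
\label{eq:mean}
  \E_z\,\nu=\overline\nu(z_0)+O(M^C/K).
\end{equation}
In the same way, the mean number of lattice points in the cone over $Q_a^+$ with
$|p_x|\le2M$ is $O(M^C)$.

\smallskip\noindent{\em 2. The grid of a cell.}
Let $\zeta(z)=e^{-u}\xi_a(X)$, and let $\zeta_i$ be its coordinate of largest absolute value
at $z_0$. Then $1\ll|\zeta_i|\ll M$. Let a hat denote omission of the $i$th coordinate, and put
\[
  \alpha=\hat\zeta/\zeta_i,\qquad\beta=1/\zeta_i,\qquad\cL(z)=\cL(\alpha,\beta).
\]
A vector $x\in\Z^n$ corresponds to the point $(r,w)\in\cL(z)$ with $(q,h)=(x_i,\hat x)$.
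In these terms,
\[
  p_x=N^n\log(1+\zeta_ir/N^n),\qquad
  \hat x/N=w,\qquad x_i/N=\beta-\alpha\cdot w+r/N^n .
\]
Freeze $\zeta$ at $z_0$ and let $N\to\infty$ on the right sides. Then $\psi(z_0,p,y)$
becomes a function $\Psi(r,w)\ge0$. Its Lipschitz norm and the radius of its support are
$O(M^C)$, and $\int\Psi=\overline\nu(z_0)$ by (\ref{eq:J}). Let $\widetilde\Psi(\cL)$ be the
sum of $\Psi$ over a grid $\cL$. By the last remark in Step 1,
\begin{equation}
\label{eq:freeze}
  \E_z\,|\nu(z)-\widetilde\Psi(\cL(z))|\ll M^C/K .
\end{equation}

\smallskip\noindent{\em 3. Truncation.}
Let $0\le\kappa\le1$ be a function of the underlying lattice, with $\|\kappa\|\ll1$. We take it
to be $1$ when the shortest vector has length at least $2/R$, and $0$ when that length is at
most $1/R$. Then $\int\kappa=1-O(1/R)$. Put
\[
  F=\Big(\widetilde\Psi-\int\Psi\Big)\,\kappa .
\]
This function has mean zero on every fiber, and $\|F\|\ll R^C$.

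By (C), the averages of $\kappa(\cL(z))$ and $(\widetilde\Psi\kappa)(\cL(z))$ are within
$O(M^C/R)$ of $1$ and $\int\Psi$ respectively. By (\ref{eq:mean}) and (\ref{eq:freeze}), the
average of $\widetilde\Psi(\cL(z))$ is also within $O(M^C/R)$ of $\int\Psi$. So the nonnegative
function $\widetilde\Psi(1-\kappa)$ has average $O(M^C/R)$, and therefore
\[
  \E_z\,|\nu(z)-\overline\nu(z)-F(\cL(z))|\ll M^C/R .
\]
It remains to bound $\E_z[F(\cL(z))\,G(z)]$.

\smallskip\noindent{\em 4. Shearing.}
Let $e_1=\partial/\partial u$, and let $e_j=\mathbf s_{b_j}$ for $j\ge2$. Choose $t_j$
independently and uniformly in $[0,H_j]$, and replace $z$ by
\[
  z^t=z+N^{-n}\sum t_j\,e_j(z).
\]
This substitution changes the average by $O(K^C/N)$. The function $G_1(z^t)$ does not depend
on $t_1$. For $j\ge2$, invariance allows us to set $t_j=0$ in $G_j(z^t)$. The total cost of doing
so, after integration over $z_0$, is $O(R^C/N)$.

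Let $U_j^t$ be the flow determined by
\[
  A_j(w)=d\alpha(e_j)\cdot w-d\beta(e_j),
\]
with derivatives taken at $z_0$. The definition of $\cL(\alpha,\beta)$ shows that
\[
  F(\cL(z^t))=F\big(U_1^{t_1}\cdots U_k^{t_k}\cL(z)\big)+O(R^CH_k/K).
\]
Since $\alpha$ does not depend on $u$, the function $A_1=-\beta$ is constant, and (B) applies to
$U_1$. Next, $\alpha$ is the projective class of $\xi_a(X)$, so the kernel of $d\alpha$ on
$T_{X}\cT_g$ is the line $\R s_a$. By Theorem \ref{thm:flat}(ii) and the bound on angles,
$|d\alpha(e_j)|\gg M^{-C}$ for $j\ge2$. Hence (A) applies to $U_2,\ldots,U_k$.

\smallskip\noindent{\em 5. Cauchy--Schwarz.}
Let $t'$ be an independent copy of $t$, and define
\[
  f_0=F,\qquad f_j=(f_{j-1}\circ U_j^{t_j})\,(f_{j-1}\circ U_j^{t_j'}).
\]
Each $G_j$ is now bounded by one and independent of $t_j$. Applying the Cauchy--Schwarz
inequality once in each variable removes these factors (the box norm inequality,
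\cite[Appendix B]{GT}). Thus for each $z$,
\[
  \Big|\E_t\,F\big(U_1^{t_1}\cdots U_k^{t_k}\cL(z)\big)\prod G_j\Big|^{2^k}
  \le\E_{t,t'}\,f_k(\cL(z)).
\]
Let $m_j=\int_\cG f_j$. By (C), the average of the right side over $z$ is
$\E\,m_k+O(K^CN^{-c})$.

We have $|m_j|\ll R^C$ and $\|f_j\|\ll H_j^C$. Fact (B) gives $\E|m_1|\ll R^CH_1^{-c}$, and (A) gives
\[
  \E\,|m_j-m_{j-1}^2|\ll H_{j-1}^CH_j^{-c}\qquad(j\ge2).
\]
By induction, $\E|m_k|\ll R^CH_1^{-c}\ll1/R$. H\"older's inequality completes the proof.
\qed

\section{From multicurves to simple curves}
\label{sec:select}

In this section we replace the full lattice in Theorem \ref{thm:grid} by the set $\cA$.

\begin{theorem}
\label{thm:select}
Let $\chi$ be a weight of size $M$, and suppose $G=G_1Y_{b_2}\cdots Y_{b_k}$ is $M$--transverse
to $a$. Then
\[
  \Big|\int\chi\,(Z_a-\Zbar_a)\,G\,dz\Big|\ll M^CN^{-c}.
\]
\end{theorem}

\head{Proof.}
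Let $W$ be a small power of $N$, and let $V=W^8$. As before, we may assume that $M$ is at most a
small power of $N$. By (\ref{eq:aa}) we can replace $\Zbar_a$ with $Z_a^W$. So we must bound
\[
  \Sigma=\sum_{x\in\cA\cap a}\int\varphi(p_x(z))\,(\chi G)(z)\,dz,
  \qquad\varphi=\phi_a-\phi_a^W .
\]
Since $\int\varphi=0$, its Fourier transform satisfies
$|\widehat\varphi(\theta)|\ll\min(1,W|\theta|)$.

\smallskip\noindent{\em 1. Averaging along walls.}
For each $z$, define a function on $\R^{n+1}$, supported on the cube $[0,V]^{n+1}$, by
\[
  g_z(v)=V^{-n-1}(\chi G)(z+N^{-n}v).
\]
Let $\Lambda_y$ be the linear form $dP_x$ at $z$, and put
\[
  D(z,p,y)=\int\varphi(p+\Lambda_y(v))\,g_z(v)\,dv .
\]
This vanishes unless $|p|\ll V$. In the integral defining $\Sigma$, replace $z$ by $z+N^{-n}v$ and
average over the cube. Since
\[
  p_x(z+N^{-n}v)=p_x(z)+\Lambda_y(v)+O(N^{-2}),
\]
we obtain
\[
  \Sigma=\int\sum_{x\in\cA\cap a}D(z,p_x(z),y)\,dz+O(M/N).
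\]
Let $0\le\kappa(y)\le1$ be supported in $Q_a$ and equal to one on $Q_a^-$, with
$\|\kappa\|\ll\delta^{-2}$. The Cauchy--Schwarz inequality and (\ref{eq:trivial}) give
\begin{equation}
\label{eq:CS}
  \Sigma^2\ll V\int\sum_{x\in\Z^n,\ x_1>0}\kappa(y)\,D(z,p_x(z),y)^2\,dz+M^2/N^2 .
\end{equation}
The sum now runs over the whole lattice.

\smallskip\noindent{\em 2. Replacing the lattice by Lebesgue measure.}
Expand $D^2$ as an average over two points $v,v'$ of the cube. For fixed $v$ and $v'$, the product
\[
  G(z+N^{-n}v)\,G(z+N^{-n}v')
\]
is $2M$--transverse to $a$. The remaining factors form a function $\psi(z,p,y)$ to which
Theorem \ref{thm:grid} applies, with $(MV)^C$ in place of $M$. So the integral in (\ref{eq:CS}) is
equal to
\begin{equation}
\label{eq:cont}
  \iiint\kappa(y)\,D(z,p,y)^2J_a\;dp\,dy\,dz+O((MV)^CN^{-c}).
\end{equation}

\smallskip\noindent{\em 3. Averaging over hyperplanes.}
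Fix $z$. By Plancherel's theorem,
\[
  \int_{Q_a}\int D^2\,dp\,dy
  =\int_{Q_a}\int|\widehat\varphi(\theta)|^2\,|\widehat g_z(\theta\Lambda_y)|^2\,d\theta\,dy .
\]
Since $|\widehat g_z|\le M$, the range $|\theta|\le V^{-1/2}$ contributes $O(M^2W^2V^{-3/2})$.

For $\theta\ne0$, the map $(\theta,y)\mapsto\theta\Lambda_y$ is an injection into the
$n$--dimensional annihilator of $\mathbf s_a$. By Theorem \ref{thm:flat}(ii), its Jacobian is
$\gg|\theta|^{n-1}$. The restriction of $\widehat g_z$ to this annihilator is the Fourier transform
of the projection of $g_z$ along $\mathbf s_a$. That projection is $O(MV^{-n})$ and is supported on
a set of volume $O(V^n)$, so the square of its $L^2$ norm is $O(M^2V^{-n})$. Hence the range
$|\theta|>V^{-1/2}$ contributes $O(M^2V^{-(n+1)/2})$.

Inserting these bounds in (\ref{eq:cont}) and (\ref{eq:CS}), we find
\[
  \Sigma^2\ll M^C\big(W^2V^{-1/2}+V^CN^{-c}\big).
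\]
The first term in parentheses is $W^{-2}$. The second is a negative power of $N$, provided $W$ is a
small enough power of $N$.
\qed

\begin{cor}
\label{cor:peel}
Fix a compact set $\cB'\subset\cB$ and a Lipschitz function $\chi(u)$ with compact support in
$(0,1)$. Given distinct cells $a_1,\ldots,a_k$ and $m\le k$, let $E$ be the set of $X\in\cB'$ at which
none of these cells is crowded, and
\[
  \angle_X(a_i,a_j)\ge\delta/2\quad\text{whenever $i\le m$ and $j\ne i$.}
\]
Then
\[
  \int_E\bigg|\int\chi(u)\Big(\prod_{j\le k}Z_{a_j}
  -\prod_{j\le m}\Zbar_{a_j}\prod_{j>m}Z_{a_j}\Big)du\bigg|\,dX\ll\delta^{-C}N^{-c}.
\]
\end{cor}

\head{Proof.}
Let $G_1(X)$ be the sign of the inner integral for $X\in E$, and zero elsewhere. Over $E$ we have
$Z_{a_j}=Y_{a_j}$, so the difference of the two products is
\[
  \sum_{i\le m}\Big(\prod_{j<i}\Zbar_{a_j}\Big)\,(Z_{a_i}-\Zbar_{a_i})\prod_{j>i}Y_{a_j}.
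\]
Apply Theorem \ref{thm:select} to each term, including the factors $\Zbar_{a_j}$ in the weight.
\qed

\section{The Poisson limit}
\label{sec:poisson}

In this section we prove the results stated in the Introduction. Let $N$ run through the sequence
$e,e^2,e^3,\ldots$, choose $u$ uniformly in $(0,1)$, and consider the point process
\[
  \Pi_N=\big\{\big(N^n\log(\ell_X(\gamma)/Ne^u),\ [\gamma]\big):\gamma\in\cA\big\}.
\]

\begin{theorem}
\label{thm:dyadic}
For almost every $X$, the pair $(u,\Pi_N)$ converges in law to a pair $(u,\Pi)$. Given $u$, the
process $\Pi$ is Poisson, with intensity
\[
  n\,\Delta\Vol(B_X)\,e^{nu}\;dp\times\mu_X .
\]
\end{theorem}

\head{Proof.}
It is enough to treat $X$ in a compact set $\cB'\subset\cB$. The mean number of points of $\Pi_N$ in
any compact set is bounded, so the laws are tight. We will compute the factorial moments of any limit.

Fix $k\ge1$, a function $\phi$ as in \S\ref{sec:pairs}, and a function $\chi(u)\ge0$ as in
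Corollary \ref{cor:peel}. Let $\Phi_k(\Pi)$ be the sum of $\phi(q_1)\cdots\phi(q_k)$ over ordered
$k$--tuples of distinct points of $\Pi$. Let $I(u)$ be the integral of $\phi$ against the intensity
above. By (\ref{eq:J}), the sum $\sum_a\Zbar_a(X,u)$ converges uniformly to $I(u)$.

\smallskip\noindent{\em 1. Choice of $X$.}
There are $O(\delta^{-C})$ tuples of at most $k+1$ cells. Choose $\epsilon$ so small that the errors in
Corollary \ref{cor:peel}, summed over all these tuples, are still $O(N^{-c})$. We ask the same of the
errors in (\ref{eq:ab}), for weights of size $\delta^{-C}$.

Call two distinct cells {\em close} at $X$ if $\angle_X(a,b)<\delta$. On $\cB'$, the indicator function
of this condition is dominated by a function of Lipschitz norm $O(\delta^{-C})$, supported where
$\angle_X(a,b)\le2\delta$. So (\ref{eq:ab}) and Theorem \ref{thm:angle} give
\[
  \int_{\cB'}\int\chi\sum_{a,b\text{ close}}Z_aZ_b\;du\,dX\ll(\log N)^{-3}.
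\]
This bound is summable over our sequence of $N$. So are $N^{-c}$ and the bound in
Proposition \ref{prop:crowd}. Hence for almost every $X$, the following three quantities tend to zero:
\begin{enumerate}
\item[(a)] the proportion of cells that are crowded at $X$;
\item[(b)] the integral $\int\chi\sum_{a,b\text{ close}}Z_aZ_b\,du$; and
\item[(c)] the sum of the absolute values of the inner integrals in Corollary \ref{cor:peel}, over all $m$
and all tuples of at most $k+1$ cells for which $X\in E$.
\end{enumerate}
Fix such an $X$. In the rest of the proof, sums run over cells that are not crowded at $X$.

\smallskip\noindent{\em 2. The main term.}
Let $Z=\sum_aZ_a$, and let
\[
  \Phi^*=\sum Z_{a_1}\cdots Z_{a_k},
\]
summed over $k$--tuples of distinct cells, no two of which are close. By (a) and
Theorem \ref{thm:angle}, the proportion of $k$--tuples omitted tends to zero. Therefore (c) gives
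\begin{equation}
\label{eq:moment}
  \int\chi\,\Phi^*\,du\to\int\chi\,I^k\,du .
\end{equation}

We claim $\Phi_k(\Pi_N)-\Phi^*\to0$ in measure, with respect to $\chi\,du$. By (\ref{eq:outside}),
(\ref{eq:trivial}) and (a), with probability tending to one every relevant curve lies in a cell that is
not crowded. Such a cell contributes at most one term to $Z$. The total number of relevant curves is
bounded in probability. So, by Theorem \ref{thm:flat}(i) and the continuity of $\phi$, we may use
$\phi_a(p_x)$ in place of the true values of $\phi$. Finally, the tuples containing a close pair contribute
at most $k^2Z^{k-2}\sum_{\text{close}}Z_aZ_b$, which tends to zero in measure by (b).

\smallskip\noindent{\em 3. Uniform integrability.}
Next we show that $\int\chi\,\Phi^*Z\,du=O(1)$. The terms $Z_{a_1}\cdots Z_{a_k}Z_b$ of $\Phi^*Z$ are of
three kinds.

Those where $b$ is one of the $a_j$ sum to at most $k\Phi^*$. Those with $\angle_X(b,a_j)\ge\delta/2$ for
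all $j$ contribute $O(1)$, by (c). In the remaining terms $b$ is a new cell, within $\delta/2$ of one of the
$a_j$, say $a_k$. By the triangle inequality, $\angle_X(b,a_j)\ge\delta/2$ for all $j<k$. So (c), with
$m=k-1$, allows us to replace $Z_{a_j}$ by $\Zbar_{a_j}$ for $j<k$. The resulting sum is at most a constant
times the quantity in (b).

Since $\Phi^*\le Z^k$, the integral of $(\Phi^*)^{1+1/k}$ against $\chi\,du$ is bounded. Thus $\Phi^*$ is
uniformly integrable.

\smallskip\noindent{\em 4. Identification of the limit.}
By Steps 2 and 3, every subsequential limit $(u,\Pi)$ satisfies
\[
  \E\big[\chi(u)\,\Phi_k(\Pi)\big]=\int\chi\,I^k\,du .
\]
This identity does not involve $\epsilon$. For almost every $X$, it holds for all $k$, and for countable dense
families of functions $\chi$ and $\phi$. Thus $\E[\Phi_k(\Pi)\mid u]=I(u)^k$, and
\[
  \E\Big[\prod_{q\in\Pi}(1-\phi(q))\ \Big|\ u\Big]=\sum_{k\ge0}\frac{(-I(u))^k}{k!}=e^{-I(u)} .
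\]
These equations characterize the Poisson process.
\qed

\head{Proof of Theorem \ref{thm:main}.}
Write $t=\Delta\Vol(B_X)(Ne^u)^n$, with $\log N\in\Z$ and $0\le u<1$. A curve at bounded position $p$ in
$\Pi_N$ satisfies
\[
  \tau(\gamma)-t=n\,\Delta\Vol(B_X)\,e^{nu}\,p+o(1).
\]
After this change of variable, the limit in Theorem \ref{thm:dyadic} has intensity $ds\times\mu_X$ and is
independent of $u$. So the convergence persists when $u$ is given any probability density, uniformly over
compact sets of densities in $L^1$.

Up to an arbitrarily small error, the uniform measure on $[0,T]$ involves only boundedly many values of $N$,
all tending to infinity with $T$. For each of them, the weight on $u$ is a bounded multiple of $e^{nu}$,
restricted to an interval. These weights form a compact family, and the Theorem follows.
\qed

\head{Proof of Theorem \ref{thm:gaps}.}
Let $\cA$ be the set of all simple closed curves. The first limit is a special case of
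Theorem \ref{thm:main}. For $k=0$ and $T=\tau_{J+1}\sim J$, it reads
\[
  \frac1J\sum_{j\le J}\max(0,\tau_{j+1}-\tau_j-s)\to e^{-s}.
\]
The functions on the left are convex in $s$, and their limit is smooth. So their right derivatives converge,
which is the second limit.
\qed

\head{Proof of Corollary \ref{cor:SX}.}
Let $f$ be continuous on $\PML_g$, and let $A_H$ be $1/H$ times the sum of $f([\gamma])$ over the curves with
$\tau(\gamma)\in[t,t+H]$. For fixed $H_0$, the number of curves in $[t,t+H_0]$ converges in law, and its mean
tends to the mean $H_0$ of the limit. It is therefore uniformly integrable, and Theorem \ref{thm:main} gives
\[
  \limsup_{T\to\infty}\ \E\,\Big|A_{H_0}-\int f\,d\mu_X\Big|\ll H_0^{-1/2}.
\]
Cut a window of length $H$ into windows of length $H_0$, and let $H_0\to\infty$. This shows
$A_H\to\int f\,d\mu_X$ in $L^1$. To conclude, note that the average of $\lambda/\ell_X(\lambda)$ with respect to
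$\mu_X$ is $S_X/\ell_X(S_X)$.
\qed

\head{Proof of Corollary \ref{cor:walls}.}
Let $p=L^n\log(\ell_X(\gamma)/L)$. On bounded sets, the magnified wall of $\gamma$ has the equation
\[
  p+d\log\ell_\gamma(v)=O(L^{-n}).
\]
By Theorem \ref{thm:main}, the pairs $(p,[\gamma])$ converge to a Poisson process of intensity
$n\Delta\Vol(B_X)\,dp\times\mu_X$. The mean number of limiting hyperplanes separating $0$ from $v$ is therefore
\[
  n\Delta\Vol(B_X)\int|d\log\ell_\lambda(v)|\,d\mu_X
  =(n+1)\Delta\int_{B_X}|d\ell_\lambda(v)|\;d\!\Vol(\lambda),
\]
by integration in polar coordinates.
\qed

\end{document}
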